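# Class groups of unbounded $n$-rank in degree coprime to $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A folklore conjecture says that the $n$-rank of the class group is unbounded among number fields of any fixed degree $d>1$. It is classical when $n\mid d$, but no case with $\gcd(n,d)=1$ was known. For every $n\ge2$, and over every base number field, we prove it for a positive proportion of the degrees coprime to $n$. For example, the $3$-rank is unbounded in degree $10$ and in the prime degree $1093$, and the $2$-rank is unbounded in degree $15$. The tool is a genus inequality that does not require the ramification indices to have a common factor.

## 1. Introduction

For a finite abelian group $C$, let $\operatorname{rk}_n C$ be the largest $r$ such that $(\mathbb Z/n)^r$ is a subgroup, or equivalently a quotient, of $C$. For $n,d\ge2$, consider the following statement.

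> $\mathbf C(n,d)$: for every number field $k$, the rank $\operatorname{rk}_n\operatorname{Cl}(K)$ is unbounded as $K$ runs over the extensions of $k$ of degree $d$.

It is conjectured that $\mathbf C(n,d)$ always holds [BG, Conjecture 1.2].

### Previous results

If $n\mid d$, the conjecture follows from genus theory, by Brumer [Br] and Roquette–Zassenhaus [RZ]. Their method uses primes of $k$ all of whose ramification indices in $K$ are divisible by $n$. Such primes exist only if $n\mid d$.

For $\gcd(n,d)=1$, the papers [BG], [GL1], [GL2] and [GG] all record that not a single case is known, even for $k=\mathbb Q$. I know of no later case.

The best general results give ranks that are bounded in terms of $d$. Improving on Azuhata and Ichimura, Nakano [Na] obtained infinitely many fields of degree $d$ with $n$-rank at least $\lfloor d/2\rfloor+1$. For $d>(n-1)^2$, Levin [Le] obtained $n$-rank at least
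$$\left\lfloor\frac{d+1}2\right\rfloor+\frac d{n-1}-n .$$
There are also special records, such as $2$-rank at least $11$ for infinitely many cubic fields [GL1].

### New results

Put $n^*=n$ if $n$ is odd and $n^*=2n$ if $n$ is even.

**Theorem A.** *Let $n\ge2$. Then $\mathbf C(n,d)$ holds whenever $d$ is a multiple of one of the following numbers:*

- (a) $\binom N2$, *where $N>2$ and $N\equiv2\pmod{n^*}$;*
- (b) $mq^n$, *where $m>1$ is a prime power with $m\equiv1\pmod n$ and $q\nmid n$ is a prime;*
- (c) $q^{2f+1}$, *where $q$ is a prime, $f\ge1$ and $q^f\equiv1\pmod n$;*
- (d) *the prime $1093$, if $n=3$.*

Each listed number is coprime to $n$; in (a) it is $\equiv1\pmod n$. So for every $n$, the conjecture holds for a positive proportion of the degrees coprime to $n$. Here are some small cases.

| $n$ | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|
| $d$ | 15, 27, 63 | 10, 28, 32 | 45, 125 | 21, 66 | 91, 343 | 36, 128 |

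**Corollary B.**

1. *For all $n,d\ge2$, the statement $\mathbf C(n,d^{\,j})$ holds for every $j\ge2n$.*
2. *$\mathbf C(2,d)$ holds for all $d\ge2$, except possibly when $d$ is odd and squarefree or is the square of an odd prime.*

In case (a) we also obtain a rate of growth in terms of the discriminant $\Delta_K$.

**Theorem C.** *Fix $k$ and $n$, and let $d=\binom N2$ be as in (a). There are $c>0$ and infinitely many $K/k$ of degree $d$ with*
$$\operatorname{rk}_n\operatorname{Cl}(K)\ \ge\ c\,\frac{\log|\Delta_K|}{\log\log|\Delta_K|}.$$

This is the order of magnitude that Brumer and Silverman [BS] suggested as an upper bound in fixed degree.

We do not prove the conjecture for all pairs $(n,d)$. In particular, the cases $d=2$ with $n$ odd and $(n,d)=(2,3)$ remain open.

### The method

Our method resembles the strategy that Wang [Wa, §3], following Martinet and Schmithals [Sch], uses to construct infinite $2$-class field towers. When genus theory gives too little for the field of interest, one passes to an auxiliary extension in which the ramified primes have been made to split. One then applies *relative* genus theory there, weighing the number of ramified primes against the rank of the unit group.

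Here the relative extensions are $L/L^{I}$, where $L/k$ is Galois and $I$ is an inertia group. They produce ideal classes in fields of degree divisible by $n$. The new step is to see these classes in a subfield $K\subset L$ of degree coprime to $n$. Splitting conditions make the relevant ideals descend to $K$. Multiplicative relations among conjugates then show that they stay independent in $\operatorname{Cl}(K)$.

## 2. A genus inequality

Let $L/k$ be a Galois extension of number fields with group $G$. Let $X=G/H$ be a transitive $G$-set and put $K=L^H$, so that $[K:k]=|X|$. For a finite prime $w$ of $L$, write $I_w\subset D_w$ for the inertia and decomposition groups. We also write $w$ for the normalized valuation $L^\times\to\mathbb Z$. Give $\mathbb Q^X$ its permutation action and its standard inner product.

Fix $n\geq 2$ and a $G$-stable subspace $U\subset\mathbb Q^X$. Call a finite prime $v$ of $k$ **good** if, for some $w\mid v$, there are $\lambda\in U\cap\mathbb Z^X$ and $c\in\mathbb Z^X$ such that:

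- (G1) $\lambda$ is $D_w$-invariant, and $|\operatorname{Stab}_{I_w}(x)|$ divides $\lambda(x)$ for every $x\in X$;
- (G2) $\langle c,\sigma u\rangle=\langle c,u\rangle$ for all $\sigma\in I_w$ and $u\in U$;
- (G3) the order of $\langle c,\lambda\rangle$ in the additive group $\mathbb Z/|I_w|$ is divisible by $n$.

The divisibility in (G1) is automatic if $I_w$ acts freely on the support of $\lambda$.

**Theorem 2.1.** *If there are $t$ good primes, then $\operatorname{rk}_n\operatorname{Cl}(K)\ge t-2[K:\mathbb Q]$.*

When $U$ is the line of constant functions, this is the classical bound of [RZ], up to the value of the constant.

*Proof.* For $\alpha\in K^\times$ and $x=gH$, put $\alpha_x=g\alpha$. For $\rho\in\mathbb Z^X$, put
$$\alpha^\rho=\prod_{x\in X}\alpha_x^{\rho(x)}\in L^\times .$$
Then $g(\alpha^\rho)=\alpha^{g\rho}$ for $g\in G$. Let $v_1,\dots,v_t$ be the good primes, with data $w_i,\lambda_i,c_i$.

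*Step 1: the ideals.* Fix $i$. For $x=gH$, let $\mathfrak p_x$ be the prime of $K$ below $g^{-1}w_i$. The map $x\mapsto\mathfrak p_x$ identifies $D_{w_i}\backslash X$ with the set of primes of $K$ above $v_i$, and
$$w_i(\alpha_x)=e_x\operatorname{ord}_{\mathfrak p_x}(\alpha),\qquad e_x=|\operatorname{Stab}_{I_{w_i}}(x)| .$$
By (G1), we may define a fractional ideal of $K$ by
$$\mathfrak a_i=\prod_{x\in D_{w_i}\backslash X}\mathfrak p_x^{\lambda_i(x)/e_x}.$$
These ideals are nontrivial by (G3) and have disjoint supports. So they freely generate a group $\mathcal B\cong\mathbb Z^t$.

Let $P=\{\alpha\in K^\times:(\alpha)\in\mathcal B\}$. For $\alpha\in P$, write $(\alpha)=\prod_i\mathfrak a_i^{m_i(\alpha)}$. This defines a homomorphism $\mathbf m:P\to\mathbb Z^t$, and $\mathbb Z^t/\mathbf m(P)$ embeds in $\operatorname{Cl}(K)$. By construction,
$$w_i(\alpha^\rho)=m_i(\alpha)\,\langle\rho,\lambda_i\rangle\qquad(\alpha\in P,\ \rho\in\mathbb Z^X).\tag{1}$$

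*Step 2: the units.* Put $R=U^\perp\cap\mathbb Z^X$, a $G$-stable lattice. Let $\alpha\in P$ and $\rho\in R$. By (1), the valuation of $\alpha^\rho$ at $gw_i$ is
$$w_i(\alpha^{g^{-1}\rho})=m_i(\alpha)\langle g^{-1}\rho,\lambda_i\rangle=0 .$$
At a prime above none of the $v_i$, every $\alpha_x$ has valuation zero. Hence $\alpha^\rho$ is a unit, and we obtain a homomorphism
$$\Phi:P\to\operatorname{Hom}_G(R,\mathcal O_L^\times),\qquad\Phi(\alpha)(\rho)=\alpha^\rho .$$

The torsion subgroup of the target lies in $\operatorname{Hom}(R,\mu(L))$, so it has at most $|X|$ generators. Since $R\otimes\mathbb Q$ is a direct summand of $\mathbb Q^X$, the rank of the target is at most
$$\dim\operatorname{Hom}_G(\mathbb Q^X,\mathcal O_L^\times\otimes\mathbb Q)=\dim(\mathcal O_K^\times\otimes\mathbb Q)\le[K:\mathbb Q].$$
So $P/\ker\Phi$ can be generated by $s=2[K:\mathbb Q]$ elements.

*Step 3: the ramification.* Let $\alpha\in\ker\Phi$. By (G2), we have $\sigma c_i-c_i\in R$ for all $\sigma\in I_{w_i}$. Therefore $\alpha^{c_i}$ is fixed by $I_{w_i}$. The extension $L/L^{I_{w_i}}$ is totally ramified at $w_i$, so $|I_{w_i}|$ divides
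$$w_i(\alpha^{c_i})=m_i(\alpha)\langle c_i,\lambda_i\rangle .$$
By (G3), $n\mid m_i(\alpha)$. Thus $\mathbf m(\ker\Phi)\subset n\mathbb Z^t$.

It follows that $\mathbf m(P)\subset\Lambda+n\mathbb Z^t$ for a subgroup $\Lambda$ generated by $s$ elements. We may assume $t>s$. Then $\mathbb Z^t/\Lambda$ surjects onto $\mathbb Z^{t-s}$, so $\mathbb Z^t/\mathbf m(P)$ surjects onto $(\mathbb Z/n)^{t-s}$. ∎

We also need two standard facts.

**Lemma 2.2.**

1. *For all $k,n,t$, there is a cyclic extension $K/k$ of degree $n$ that is totally ramified at $t$ or more finite primes. It satisfies $\operatorname{rk}_n\operatorname{Cl}(K)\ge t-2[K:\mathbb Q]$.*
2. *If $K'/K$ is totally ramified at some finite prime, then $\operatorname{Cl}(K)$ is a quotient of $\operatorname{Cl}(K')$. Consequently $\mathbf C(n,d)$ implies $\mathbf C(n,d')$ for every multiple $d'$ of $d$.*

*Proof.* (1) Choose $t$ rational primes $\ell_i\equiv1\pmod n$ unramified in $k$, and Dirichlet characters $\chi_i$ of order $n$ and conductor $\ell_i$. Let $K$ be the compositum of $k$ with the field cut out by $\prod\chi_i$. Apply Theorem 2.1 with $X=G$, with $U$ the constants, with $\lambda=1$, and with $c$ a standard basis vector.

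(2) The field $K'$ is linearly disjoint from the Hilbert class field of $K$, so the norm map on class groups is surjective. Eisenstein polynomials give such extensions of every degree. ∎

So it suffices to prove Theorem A for the listed degrees, or for divisors of them.

## 3. Pairs of roots: Theorem A(a) and Theorem C

Put $e=n^*$ and write $N=2+je$ with $j\ge1$.

### The fields

Fix two distinct rational primes $\ell',\ell''$ that split completely in $k$. Let $\ell_1,\dots,\ell_t$ be the first $t$ primes greater than $\max(N,\ell',\ell'',|\Delta_k|)$. By the Chinese remainder theorem, there is a monic $h\in\mathbb Z[T]$ of degree $N$ such that:

- $h$ is irreducible modulo $\ell'$;
- modulo $\ell''$, it is a linear polynomial times an irreducible one;
- for each $\ell=\ell_i$,
$$h\equiv T(T-1)\prod_{a=2}^{j+1}(T-a)^e+\ell\pmod{\ell^2};$$
- its coefficients lie between $0$ and $\ell'\ell''\prod_i\ell_i^2$.

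Let $L$ be the splitting field of $h$ over $k$. Its group $G$ contains an $N$-cycle and an $(N-1)$-cycle, so it is $2$-transitive on the roots. Let $X$ be the set of unordered pairs of roots. The corresponding field $K$ has degree $\binom N2$ over $k$.

Let $U\subset\mathbb Q^X$ be the $G$-stable space of functions
$$u_b(\{\theta,\theta'\})=b(\theta)+b(\theta'),$$
where $b$ runs over the $\mathbb Q$-valued functions on the roots.

### Every prime $v$ of $k$ above an $\ell_i$ is good

Fix $w\mid v$. By Hensel's lemma, over $k_v$ we have
$$h=(T-\theta_1)(T-\theta_2)\prod_{a=2}^{j+1}h_a,\qquad h_a\equiv(T-a)^e\pmod v .$$
The value $h(a)$ has valuation $1$, and the factors other than $h_a$ take unit values at $a$. So $h_a(T+a)$ is Eisenstein.

Since $v\nmid e$, the maximal unramified extension of $k_v$ has a unique extension of degree $e$. This extension is cyclic, and each root of each $h_a$ generates it. Thus $|I_w|=e$, the group $D_w$ fixes $\theta_1$ and $\theta_2$, and $I_w$ acts freely on the other roots $\theta_3,\dots,\theta_N$.

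Take $\lambda=u_b$, where $b(\theta_1)=1$, $b(\theta_2)=-1$, and $b$ vanishes elsewhere. It is $D_w$-invariant. Its support consists of the pairs $\{\theta_1,\theta_r\}$ and $\{\theta_2,\theta_r\}$ with $r\ge3$, and $I_w$ acts freely on these. This gives (G1).

Take $c=\delta_{\{\theta_1,\theta_3\}}-\delta_{\{\theta_2,\theta_3\}}$. For every function $b$ on the roots,
$$\langle c,u_b\rangle=b(\theta_1)-b(\theta_2),$$
which gives (G2). Finally, $\langle c,\lambda\rangle=2$ has order $n$ in $\mathbb Z/n^*$, which gives (G3).

Theorem 2.1 now yields
$$\operatorname{rk}_n\operatorname{Cl}(K)\ge t-N(N-1)[k:\mathbb Q].\tag{2}$$
Letting $t\to\infty$ proves Theorem A(a).

### The discriminant

By Chebyshev's estimates, $\log|\operatorname{disc}h|\ll t\log t$, with a constant depending only on $k$ and $N$. The field $K$ lies in the compositum of $k$, $\mathbb Q(\theta)$ and $\mathbb Q(\theta')$ for two roots $\theta,\theta'$. Root discriminants are submultiplicative in composita and do not increase on passing to subfields. Hence $\log|\Delta_K|\ll t\log t$.

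By (2) and Hermite's theorem, $|\Delta_K|\to\infty$ as $t\to\infty$. Therefore $\log|\Delta_K|/\log\log|\Delta_K|\ll t$, and (2) proves Theorem C. ∎

**Example.** Let $F/\mathbb Q$ be a quintic field whose Galois closure has group $S_5$, and let $K$ be its degree $10$ resolvent field for unordered pairs. Suppose that $t$ primes other than $3$ factor in $F$ as $\mathfrak p_1\mathfrak p_2\mathfrak p_3^3$. The argument above gives $\operatorname{rk}_3\operatorname{Cl}(K)\ge t-20$. In $K$ these primes have ramification indices $1,3,3,3$, so classical genus theory does not detect them.

## 4. Solvable fields: Theorem A(b), (c) and Corollary B

We first construct auxiliary extensions in which prescribed primes split completely. They play the role that the Hilbert class field plays in [Sch] and [Wa]. The construction is standard.

**Lemma 4.1.** *Let $E/k$ be Galois with finite group $\Gamma$. Let $q$ be a prime, $V$ a finite $\mathbb F_q[\Gamma]$-module, and $S$ a finite set of primes of $k$. There is a Galois extension $E'/k$ containing $E$, with group $V\rtimes\Gamma$, such that every prime of $E$ above $S$ splits completely in $E'$.*

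*Proof.* The module $V$ is a quotient of some $\mathbb F_q[\Gamma]^r$. By passing to a subfield at the end, we may assume $V=\mathbb F_q[\Gamma]^r$. Choose distinct primes $v_1,\dots,v_r\notin S$ that split completely in $E$, and primes $\mathfrak q_i\mid v_i$ of $E$.

By the Grunwald–Wang theorem, a character $G_E\to\mathbb Z/q$ can be prescribed arbitrarily on the decomposition groups of finitely many primes. There is no exceptional case for prime exponent [NSW, §9.2]. Choose $\chi_i$ locally nontrivial at $\mathfrak q_i$ and locally trivial at all other primes above $S\cup\{v_1,\dots,v_r\}$.

The conjugates $\gamma\chi_i$, for $\gamma\in\Gamma$ and $1\le i\le r$, are linearly independent, as one sees by localizing at the primes $\gamma\mathfrak q_i$. They cut out a field $E'$ that is Galois over $k$ and has the required splitting. The $\Gamma$-module $\operatorname{Gal}(E'/E)$ is dual to a free $\mathbb F_q[\Gamma]$-module of rank $r$, so it is isomorphic to $V$. The group extension splits because $H^2(\Gamma,V)=0$. ∎

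### The group and the fields

Let $m>1$ be a prime power with $m\equiv1\pmod n$, and let $q\nmid n$ be a prime. Let $\mu\subset\mathbb F_m^\times$ be the subgroup of order $n$. The group $\Gamma=\mathbb F_m\rtimes\mu$ acts on $\mathbb F_m$ by affine maps. Define a space $V$ of functions $\mathbb F_m\to\mathbb F_q$ as follows.

- For (b), $V$ consists of all functions.
- For (c), $m=q^f$ and $V$ consists of the $\mathbb F_q$-affine functions, so $|V|=q^{f+1}$.

In both cases $V$ is $\Gamma$-stable, contains the constants, and separates points. Put $G=V\rtimes\Gamma$.

By Lemma 2.2, choose $L_0/k$ with group $\mu$, totally ramified at a set $S$ of $t$ primes. Apply Lemma 4.1 twice, first to the $\mu$-module $\mathbb F_m$ and then to the $\Gamma$-module $V$. We obtain $L/k$ with group $G$ such that the primes of $L_0$ above $S$ split completely in $L$.

For $w$ above $v\in S$, the group $D_w=I_w$ is therefore a complement to the normal subgroup $V\rtimes\mathbb F_m$. That subgroup is solvable of order coprime to $n$, so all complements are conjugate by the Schur–Zassenhaus theorem. After replacing $w$ by a conjugate, we have
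$$D_w=I_w=\mu .$$

### The permutation representation

Let $X$ be the set of pairs $(x,\psi)$, where $x\in\mathbb F_m$ and $\psi$ is the restriction of an element of $V$ to the set $x+\mu$. The group $G$ acts transitively on $X$ by
$$\varphi\cdot(x,\psi)=(x,\psi+\varphi|_{x+\mu}),\qquad\gamma\cdot(x,\psi)=(\gamma x,\psi\circ\gamma^{-1})$$
for $\varphi\in V$ and $\gamma\in\Gamma$. In case (b) we have $|X|=mq^n$. In case (c), $|X|$ divides $q^{2f+1}$.

The group $G$ also acts on $\Omega=\mathbb F_m\times\mathbb F_q$, by $\varphi(y,z)=(y,z+\varphi(y))$ and $\gamma(y,z)=(\gamma y,z)$. For $\omega\in\Omega$, let $u_\omega\in\mathbb Z^X$ be the indicator function of the pairs $(x,\psi)$ for which $\omega$ lies on the graph of $\psi$. Then $gu_\omega=u_{g\omega}$, so the span $U$ of the $u_\omega$ is $G$-stable.

### Every $v\in S$ is good

Take $\lambda=u_{(0,0)}$, which is $\mu$-invariant. On its support we have $0\in x+\mu$, so $x\ne0$. Hence $\mu$ acts freely on the support, and (G1) holds.

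Let $V_0$ be the space of restrictions of $V$ to the set $-1+\mu$, which contains $0$. Define
$$c(x,\psi)=\begin{cases}1&\text{if }x=-1\text{ and }\psi(0)=0,\\-1&\text{if }x=-1\text{ and }\psi(0)=1,\\0&\text{otherwise.}\end{cases}$$

We claim that $\langle c,u_{(y,z)}\rangle=0$ whenever $y\ne0$. This is clear if $y\notin-1+\mu$. Otherwise the linear map $V_0\to\mathbb F_q^2$ given by $\psi\mapsto(\psi(0),\psi(y))$ is surjective, because $V$ contains the constants and separates points. Its fibres over $(0,z)$ and $(1,z)$ have the same size, which proves the claim.

Thus $\omega\mapsto\langle c,u_\omega\rangle$ is supported on $\{0\}\times\mathbb F_q$, a set that $\mu$ fixes pointwise. This gives (G2). Finally, $\langle c,\lambda\rangle=|V_0|/q$ is a power of $q$, so it has order $n$ in $\mathbb Z/n$. This gives (G3).

Theorem 2.1 now proves $\mathbf C(n,|X|)$, and hence parts (b) and (c). ∎

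### Proof of Corollary B

(1) Let $q$ be a prime dividing $d$, and write $n=q^an'$ with $q\nmid n'$. If $n'=1$, then $n\mid d^{\,j}$ and Lemma 2.2 applies.

Otherwise, let $f\le n'-1$ be the order of $q$ modulo $n'$. By (c), there are fields $K$ of degree $q^{2f+1}$ over $k$ with arbitrarily large $n'$-rank. If $a>0$, apply Lemma 2.2 over $K$. It gives an extension of degree $q^a$ with arbitrarily large $q^a$-rank and with $n'$-rank at least that of $K$. This proves $\mathbf C(n,q^{2f+1+a})$. Since $2f+1+a\le2n$, that degree divides $d^{\,j}$.

(2) Lemma 2.2 covers even $d$. An odd $d$ that is neither squarefree nor the square of a prime is divisible by $mq^2$ for some odd primes $m$ and $q$, possibly equal. Apply (b). ∎

## 5. A prime degree: Theorem A(d)

Here we use a submodule that exists only modulo $3$, so we need a modular version of Theorem 2.1. Forcing a Selmer group to be large through its local conditions is an idea that goes back to Cassels.

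### 5.1. A modular genus inequality

Keep the notation $L,G,X,K$ of §2.

**Proposition 5.1.** *Let $p$ be a prime, $M=\mathbb F_p^X$, and $W\subset M$ a $G$-submodule. Suppose that $\sigma\in G$ satisfies*
$$W\cap(\sigma-1)M\ne(\sigma-1)W .$$
*If $t$ finite primes $v$ of $k$ have a prime $w\mid v$ with $D_w=I_w=\langle\sigma\rangle$, then $\operatorname{rk}_p\operatorname{Cl}(K)\ge t-2[K:\mathbb Q]$.*

*Proof.* Choose $u\in M$ with $(\sigma-1)u\in W\setminus(\sigma-1)W$. At each of the $t$ primes, the cocycle $\gamma\mapsto\gamma u-u$ defines a class $\xi_v\in H^1(k_v,W)$. This class is nonzero on inertia and maps to zero in $H^1(k_v,M)$.

Define local conditions $\mathcal L_v\subset H^1(k_v,W)$. At these $t$ primes, put $\mathcal L_v=H^1_{\rm ur}+\mathbb F_p\xi_v$. At the other finite primes, put $\mathcal L_v=H^1_{\rm ur}$. At the infinite places, put $\mathcal L_v=0$.

Let $\operatorname{Sel}\subset H^1(k,W)$ be the resulting Selmer group and $\operatorname{Sel}^*$ its dual Selmer group. Write $h^0=\dim H^0$. The Greenberg–Wiles formula [NSW, Theorem 8.7.9] states that
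$$\dim\operatorname{Sel}-\dim\operatorname{Sel}^*=h^0(k,W)-h^0(k,\operatorname{Hom}(W,\mu_p))+\sum_v\bigl(\dim\mathcal L_v-h^0(k_v,W)\bigr).$$
At every finite prime, $\dim H^1_{\rm ur}(k_v,W)=h^0(k_v,W)$. Therefore
$$\dim\operatorname{Sel}\ge t-(1+[k:\mathbb Q])\dim W .$$

The kernel of $H^1(k,W)\to H^1(k,M)$ has dimension at most $\dim M/W$. So the image of $\operatorname{Sel}$ has dimension at least
$$t-|X|-[k:\mathbb Q]\dim W\ \ge\ t-2[K:\mathbb Q].$$
This image consists of classes that are unramified at all finite places and trivial at all infinite places. Under Shapiro's isomorphism $H^1(k,M)=\operatorname{Hom}(G_K,\mathbb F_p)$, such classes are everywhere unramified characters. They therefore lie in $\operatorname{Hom}(\operatorname{Cl}(K),\mathbb F_p)$. ∎

### 5.2. The module

Let $p=3$ and $G=\mathrm{SL}_7(\mathbb F_3)$. This group has trivial centre and acts transitively on $X=\mathbb P^6(\mathbb F_3)$, which has $1093$ points. Quadratic forms on $\mathbb F_3^7$ define functions on $X$, and distinct forms give distinct functions. Let $W\subset M$ be the submodule of quadratic forms.

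Let $\sigma$ be unipotent with Jordan blocks of sizes $2,2,3$. Choose a basis $x_1,y_1,x_2,y_2,z_1,z_2,z_3$ of the linear forms such that $\sigma x_i=x_i+y_i$, $\sigma y_i=y_i$, and the span of the $z_j$ is $\sigma$-stable. Put
$$\lambda=x_1y_2-x_2y_1\in W .$$
This form is $\sigma$-invariant. It vanishes at the fixed points of $\sigma$, since $y_1=y_2=0$ there. All other orbits have length $3$. So $\lambda$ sums to zero on every orbit, which means that $\lambda\in(\sigma-1)M$.

For $Q\in W$, let $\varepsilon(Q)$ be the coefficient of $x_1y_2$ minus the coefficient of $x_2y_1$. The only monomial whose image under $\sigma-1$ involves either term is $x_1x_2$, and
$$(\sigma-1)(x_1x_2)=x_1y_2+x_2y_1+y_1y_2 .$$
Hence $\varepsilon$ vanishes on $(\sigma-1)W$. Since $\varepsilon(\lambda)=2\ne0$, the element $\sigma$ satisfies the hypothesis of Proposition 5.1.

### 5.3. A regular realization of $G$

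We use two published results.

- **Rigidity** [Se, Theorem 8.2.1]. Let $(C_1,C_2,C_3)$ be conjugacy classes of a finite group with trivial centre. Suppose that the triples in $C_1\times C_2\times C_3$ with product $1$ generate the group and form a single orbit under conjugation. Suppose also that $C_1$ is rational, and that $C_2,C_3$ are Galois conjugate classes defined over a quadratic field. Then the group is the Galois group of a regular extension of $\mathbb Q(T)$ with three branch points and inertia generators in the $C_i$.
- **Maximal subgroups** [BHR, Tables 8.35 and 8.36]. Every maximal subgroup of $\mathrm{SL}_7(\mathbb F_3)$ is reducible, or has order $1093\cdot7$, or is an orthogonal group $\mathrm{SO}_7(\mathbb F_3)$.

Let $A$ and $B$ be the companion matrices over $\mathbb F_3$ of the coprime polynomials
$$a(T)=(T-1)^3(T^2+T-1)^2,\qquad b(T)=(T+1)^3(T^2-T-1)^2=-a(-T).$$
Then $\det A=1$, and $B$ is conjugate to $-A$. Since $\mathrm{GL}_7(\mathbb F_3)=G\times\{\pm1\}$, conjugacy under $G$ is the same as conjugacy under $\mathrm{GL}_7(\mathbb F_3)$. Put
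$$g_1=-BA^{-1},\qquad g_2=A,\qquad g_3=-B^{-1}.$$
These elements lie in $G$ and have product $1$.

*The classes.* The matrix $A-B$ has rank one, and $\det(BA^{-1})=-1$. So $BA^{-1}$ is a reflection. Thus $g_1$ is an involution, and its class is rational.

The roots of $T^2+T-1$ are $\beta$ and $\beta^3$, where $\beta\in\mathbb F_9$ has order $8$. Hence $A$ has order $24$ and is not conjugate to $A^{-1}$. Moreover, $A^8$ is unipotent with blocks $2,2,3$. For $j$ coprime to $24$, the power $A^j$ is conjugate to $A$ if $j\equiv1,3\pmod8$, and to $A^{-1}$ otherwise. Since $g_3$ is conjugate to $A^{-1}$, the classes of $g_2$ and $g_3$ are Galois conjugate and defined over $\mathbb Q(\sqrt{-2})$.

*Uniqueness of the triple.* The following argument is Levelt's. Let $(h_1,h_2,h_3)$ be any triple in these classes with product $1$. Put $A'=h_2$ and $B'=-h_3^{-1}$. They have characteristic polynomials $a$ and $b$. Also $A'-B'$ has rank one, because $B'A'^{-1}=-h_1$ is a reflection.

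Suppose that $A'$ and $B'$ had a common proper nonzero invariant subspace. The rank one map $A'-B'$ would vanish on that subspace or on the quotient, so $a$ and $b$ would have a common factor. Hence the pair is irreducible.

Choose $\xi\ne0$ such that $\xi,A'\xi,\dots,A'^5\xi$ lie in $\ker(A'-B')$; these are six linear conditions. Then $A'^i\xi=B'^i\xi$ for $0\le i\le6$. If these seven vectors were dependent, the first six would span a common proper invariant subspace. So they form a basis, and in this basis $(A',B')=(A,B)$. The triple is therefore unique up to conjugation.

*Generation.* The group $\langle g_1,g_2,g_3\rangle$ is irreducible and has even order. It lies in no orthogonal group, because an orthogonal matrix is similar to its inverse and $A$ is not. So it is all of $G$.

By rigidity and base change, there is a regular Galois extension $E/k(T)$ with group $G$. It has a branch point $\tau$, which we may take to be finite, with an inertia group equal to $\langle A\rangle$.

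### 5.4. Specialization

Let $y$ be a primitive element of $E$ that is integral over $k[T]$, with minimal polynomial $F(T,Y)$. Puiseux expansion at $\tau$ gives an embedding $E\subset k'((s))$, where $s^{24}=T-\tau$ and $k'$ is a number field containing $k$, $\tau$ and $\mu_{24}$. We choose it so that $A$ acts by $s\mapsto\zeta s$ for a primitive $24$th root of unity $\zeta$. The conjugates $gy$ lie in $k'[[s]]$. By Eisenstein's theorem on algebraic power series, their coefficients are integral outside a finite set of primes.

Choose $t$ primes $v\nmid6$ of $k$ that split completely in $k'$ and lie below no prime of that finite set. For each of them, fix an embedding $k'\subset k_v$ and a uniformizer $\pi_v$.

Hilbert subsets of $k$ are dense in every finite product of completions. So there is $T_0\in k$ such that $F(T_0,Y)$ is irreducible over $k$ and
$$T_0-\tau\in\pi_v^8(1+\pi_v\mathcal O_v)$$
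for each chosen $v$. The specialization $L$ of $E$ at $T_0$ is then a Galois extension of $k$ with group $G$.

Fix one such $v$. As $v\nmid2$, we have $T_0-\tau=\varpi^8$ for a uniformizer $\varpi$. Put $s_0=\varpi^{1/3}$. Then $s_0^{24}=T_0-\tau$, and $k_v(s_0)/k_v$ is a totally ramified cyclic cubic extension.

The series $gy$ converge at $s=s_0$, and evaluating them embeds $L$ in $k_v(s_0)$. The automorphism $s_0\mapsto\zeta^8s_0$ induces $A^8\ne1$ on $L$. For the corresponding prime $w$ we therefore have $L_w=k_v(s_0)$ and
$$D_w=I_w=\langle A^8\rangle .$$

By §5.2, Proposition 5.1 applies with $\sigma=A^8$. The subfield $K\subset L$ of degree $1093$ over $k$ satisfies
$$\operatorname{rk}_3\operatorname{Cl}(K)\ge t-2186\,[k:\mathbb Q].$$
Since $t$ is arbitrary, this completes the proof of Theorem A. ∎
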